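\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}

\title{Quantum simulation at the spectral norm by random ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a general Hamiltonian $H=\sum_{j=1}^L H_j$, the proven cost of simulation by product formulas or by qubitization grows with $\sum_j\norm{H_j}$, which can be much larger than $\norm{H}$. We show that when the summands of a product formula are randomly permuted, its error depends only on $\norm{H}$ and $\lVert\sum_jH_j^2\rVert$. As a consequence, any real linear combination of $L$ Pauli strings can be simulated for time $t$, on arbitrary inputs, using $L\norm{H}t\polylog(\norm{H}t/\epsilon)$ Pauli rotations and no ancillas. Up to logarithms, this saves a factor as large as $\sqrt L$ over previous bounds. For local Hamiltonians, $\norm{H}$ can be replaced by the largest spectral norm of the interaction felt by one qubit. We also prove a lower bound for product formulas that matches our general upper bound up to a polylogarithmic factor.
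\end{abstract}

\section{Introduction}
\label{sec:intro}

Predicting how a quantum system evolves is a task at which quantum computers are expected to far outperform classical ones. The Hamiltonian is usually given as a sum $H=\sum_{j=1}^LH_j$ of Hermitian matrices that are easy to exponentiate, and the goal is to implement $V(\lambda):=\exp(\lambda H)$ at $\lambda=-it$ with error at most $\epsilon$.

The oldest method \cite{Llo96} cuts the time into $r$ segments and replaces each one by a product of exponentials of the summands. The standard choice is Suzuki's formula of order $2k$ \cite{Suz91},
\begin{equation}
\begin{aligned}
S_2(\lambda)&:=e^{\lambda H_1/2}\cdots e^{\lambda H_L/2}\,e^{\lambda H_L/2}\cdots e^{\lambda H_1/2},\\
S_{2k}(\lambda)&:=S_{2k-2}(p_k\lambda)^2\,S_{2k-2}((1-4p_k)\lambda)\,S_{2k-2}(p_k\lambda)^2,
\end{aligned}
\end{equation}
where $p_k:=1/(4-4^{1/(2k-1)})$. In terms of the \emph{1-norm} $\Gamma:=\sum_j\norm{H_j}$, it suffices to use $O(L\Gamma t(\Gamma t/\epsilon)^{1/2k})$ exponentials \cite{BACS07,CSTWZ21}.

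Childs, Ostrander, and Su \cite{COS19} proposed drawing a fresh uniformly random permutation $\sigma\in\Sym(L)$ in each segment and using the formula $S_{2k}^\sigma$ in which $H_j$ is replaced by $H_{\sigma(j)}$. With $\Lambda:=\max_j\norm{H_j}$, and with calligraphic letters for the channels of unitaries, their main theorem gives
\begin{equation}
\label{eq:cos}
\norm{\mathcal V(-it)-\bigl(\E_\sigma\,\mathcal S_{2k}^\sigma(-it/r)\bigr)^r}_\diamond
=O\biggl(\frac{(\Lambda tL)^{4k+2}}{r^{4k+1}}+\frac{(\Lambda t)^{2k+1}L^{2k}}{r^{2k}}\biggr)
\end{equation}
for $r\ge\Lambda tL$. Later work has greatly improved the dependence on the precision. For Pauli summands, Cho, Berry, and Hsieh \cite{CBH24} eliminated the second term of \eqref{eq:cos} by inserting random corrections. Murota, Dai, and Koczor \cite{MDK26} recently gave a deterministic formula with only $\Gamma t\log^{4/3+o(1)}(\Gamma t/\epsilon)$ second-order stages, for long times and fixed $L$. This nearly matches qubitization \cite{LC19}, which uses ancillas and $O(L(\Gamma t+\log(1/\epsilon)))$ controlled Pauli operations. Polylogarithmic circuit size in $1/\epsilon$ is also known for ancilla-free estimation of expectation values \cite{WZW26}.

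These general simulation bounds all share the leading factor $L\Gamma t$. Sampling the small summands \cite{Cam19,HW23} helps when the norms are uneven or the time is short, and Zlokapa, Allen, and Harrow \cite{ZAH26} showed, using piecewise constant Hamiltonians, that essentially nothing more follows from the list of norms $\norm{H_j}$. Yet the speed of the dynamics is set by $\norm{H}$, which for a sum of Pauli strings can be as small as $\Gamma/\sqrt L$. Commutator bounds \cite{CSTWZ21} replace $\Gamma$ by a local 1-norm, so they too ignore cancellation among the summands. Such cancellation has been exploited when the input state or the Hamiltonian is random \cite{ZZSLC22,CB24}, and to sharpen constant factors on lattices \cite{LWFGC26}.

In this paper we show that random ordering exploits this cancellation for every Hamiltonian and every input. Fix positive numbers $h$ and $v$, and define $\mu$, so that
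\begin{equation}
\label{eq:params}
\norm{H}\le h,\qquad \Bigl\lVert\sum_{j=1}^LH_j^2\Bigr\rVert\le v^2,\qquad \mu:=h+2v.
\end{equation}
For the unmodified algorithm of \cite{COS19} with $r\ge5^{k-1}\mu t$, we prove
\begin{equation}
\label{eq:new}
\norm{\mathcal V(-it)-\bigl(\E_\sigma\,\mathcal S_{2k}^\sigma(-it/r)\bigr)^r}_\diamond
=O\biggl(\frac{v^2\mu^{2k-1}t^{2k+1}}{r^{2k}}\biggr).
\end{equation}
The trivial choice $h=L\Lambda$, $v=\sqrt L\Lambda$ already gives \eqref{eq:cos} without its first term. For distinct Pauli strings we may always take $v\le\norm H$, so the 1-norm disappears from the bound altogether.

Section~\ref{sec:second} explains the effect at second order. The analysis in \cite{COS19} shows that products of distinct summands cancel on average, and bounds the other products one at a time. We instead regroup the other products so that an index appearing once is summed freely, which produces a factor of $H$. Section~\ref{sec:resum} does this at all orders by M\"obius inversion, and Section~\ref{sec:bounds} deduces an error bound for arbitrary product formulas.

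In Section~\ref{sec:poly} we adapt the construction of \cite{MDK26} to this bound. Section~\ref{sec:performance} then shows that
\begin{equation}
\label{eq:headline}
L\norm{H}t\,\polylog(\norm Ht/\epsilon)
\end{equation}
Pauli rotations suffice for any sum of $L$ Pauli strings when $\norm Ht\ge1$. To our knowledge, no previous algorithm achieves this, with or without ancillas.

Section~\ref{sec:local} combines random ordering with locality, a direction raised in \cite{COS19}, and replaces the local 1-norm of \cite{CSTWZ21} by a local spectral norm. Section~\ref{sec:lower} shows that product formulas can require $\Omega(Lht)$ exponentials. We close in Section~\ref{sec:discussion} with limitations and open problems.

\section{Cancellation at second order}
\label{sec:second}

Consider the third-order error of $\E_\sigma S_2^\sigma(\lambda)$. Products of three distinct summands cancel \cite[Corollary~1]{COS19}. The remaining products can be read off from the case of two summands,
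\begin{equation}
e^{\lambda A/2}e^{\lambda B}e^{\lambda A/2}-e^{\lambda(A+B)}
=\lambda^3\Bigl(\tfrac1{12}[B,[B,A]]-\tfrac1{24}[A,[A,B]]\Bigr)+O(\lambda^4).
\end{equation}
Each pair occurs in either order with probability $1/2$, so the third-order error is
\begin{equation}
\label{eq:third}
\frac{\lambda^3}{48}\sum_{j\ne l}[H_j,[H_j,H_l]]
=\frac{\lambda^3}{48}\sum_j\bigl(H_j^2H-2H_jHH_j+HH_j^2\bigr).
\end{equation}
The triangle inequality on the left gives $O(L^2\Lambda^3|\lambda|^3)$. On the right we have summed over $l$ first, and since $-hH_j^2\le H_jHH_j\le hH_j^2$, the norm is at most $v^2h|\lambda|^3/12$.

No bound of this kind holds for an arbitrary fixed ordering. Let $A$ and $B$ be two different Pauli matrices, and take $L/4$ copies each of $A$, $B$, $-A$, and $-B$, in that order. Then $H=0$ and $\lVert\sum_jH_j^2\rVert=L$, but the third-order error of $S_2$ is $(L\lambda/8)^3[A+B,[A,B]]\ne0$.

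To pass from the average operator to the average channel, we use the form of the mixing lemma \cite{Cam17,Has17} given by Chen, Huang, Kueng, and Tropp. It needs no bound for individual orderings, which the example shows to be essential.

\begin{lemma}[Mixing lemma \cite{CHKT21}]
\label{lem:mix}
If $V$ is a unitary and $U$ is a random unitary, then $\norm{\E\,\mathcal U-\mathcal V}_\diamond\le4\norm{\E U-V}$.
\end{lemma}
\begin{proof}
Let $\Delta:=U-V$ and $b:=\norm{\E\Delta}$. Then $UYU^\dagger-VYV^\dagger=\Delta YV^\dagger+VY\Delta^\dagger+\Delta Y\Delta^\dagger$. After averaging, each of the first two maps has diamond norm at most $b$. The third is completely positive, so its diamond norm is $\lVert\E\Delta^\dagger\Delta\rVert$. This is at most $2b$, because unitarity gives $\Delta^\dagger\Delta=-V^\dagger\Delta-\Delta^\dagger V$.
\end{proof}

\section{Resummation lemma}
\label{sec:resum}

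We now extend \eqref{eq:third} to all orders. Let $X_1,\dots,X_L$ be noncommuting variables, let $X:=\sum_jX_j$, and write $[L]:=\{1,\dots,L\}$. Given a homogeneous polynomial
\begin{equation}
T=\sum_{j\in[L]^s}\alpha(j_1,\dots,j_s)\,X_{j_1}\cdots X_{j_s},
\end{equation}
let $T^\sigma$ be the matrix obtained by substituting $H_{\sigma(j)}$ for $X_j$. We measure $T$ by the norm
\begin{equation}
\tn{T}:=\max_{j\in[L]^s}\ \frac1{s!}\sum_{\tau\in\Sym(s)}\bigl|\alpha(j_{\tau(1)},\dots,j_{\tau(s)})\bigr|.
\end{equation}
This norm has a useful second description. Replace the coefficients of $T$ by their absolute values and the $X_j$ by commuting variables $x_j$. Then $\tn T$ is the least $C$ for which the result is dominated, coefficient by coefficient, by $C(x_1+\dots+x_L)^s$. It follows that
\begin{equation}
\label{eq:normfacts}
\tn{TT'}\le\tn T\,\tn{T'},\qquad \tn{X^s}=1,\qquad \norm{T^\sigma}\le\tn T\,\Gamma^s.
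\end{equation}
The next lemma improves the last inequality on average over $\sigma$.

\begin{lemma}[Resummation lemma]
\label{lem:resum}
Let $T$ be homogeneous of degree $s\ge1$, and suppose that $T$ reduces to $c\,(x_1+\dots+x_L)^s$ when the variables commute. Then
\begin{equation}
\label{eq:resum}
\norm{\E_\sigma T^\sigma-cH^s}\le s!\,\tn T\,D_s,
\end{equation}
where the numbers $D_s\ge0$ are defined by
\begin{equation}
D(x)=\sum_{s\ge0}D_sx^s:=e^{hx}\,\frac{(e^{vx}-1)^2}{1-(e^{vx}-1)^2}.
\end{equation}
Furthermore, $\sum_sD_s\mu^{-s}\le5v^2/\mu^2$.
\end{lemma}

The proof uses the lattice of set partitions of $[s]$. We write $\rho\le\pi$ if $\rho$ refines $\pi$, and $\hat0$ for the partition into singletons. For $j\in[L]^s$, let $\ker j$ be the partition that groups positions carrying equal indices. Define
\begin{equation}
H_\pi:=\sum_{j:\ \ker j\ge\pi}H_{j_1}\cdots H_{j_s}.
\end{equation}
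Here each block of $\pi$ has its own index, and these indices are summed independently. For example, $H_{\{1,3\}\{2\}}=\sum_jH_jHH_j$. Estimates like the following one are familiar from noncommutative Khintchine inequalities \cite{Buc01}. Their combination with M\"obius inversion goes back to Pisier \cite{Pis00}, and was applied to products sampled without replacement in \cite{AJZ17}.

\begin{lemma}
\label{lem:contract}
Let $w_1:=h$ and $w_m:=v^m$ for $m\ge2$. Then $\norm{H_\pi}\le w(\pi):=\prod_{B\in\pi}w_{|B|}$.
\end{lemma}
\begin{proof}
We write $H_\pi$ as a composition of $s$ maps, one for each position, using a separate auxiliary register $\mathbb C^L$ for every block with at least two elements. At the rightmost position of such a block, apply $C:=\sum_jH_j\otimes\ket j$, which creates the register. At its interior positions apply $\sum_jH_j\otimes\ket j\bra j$, and at its leftmost position apply $C^\dagger$. At a singleton apply $H$. Each map acts as the identity on the other registers, and the composition is $H_\pi$. The claim follows because $\norm C^2=\lVert\sum_jH_j^2\rVert\le v^2$ and $\max_j\norm{H_j}\le v$.
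\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resum}]
If $\rho$ has at most $L$ blocks, let $\phi(\rho)$ be the mean of $\alpha(j)$ over all $j$ with $\ker j=\rho$. Otherwise set $\phi(\rho):=c$. Since $\Sym(L)$ acts transitively on the tuples with a given kernel,
\begin{equation}
\E_\sigma T^\sigma=\sum_{j\in[L]^s}\phi(\ker j)\,H_{j_1}\cdots H_{j_s}.
\end{equation}

We need two properties of $\phi$. First, $\phi(\hat0)=c$. For $s>L$ this holds by definition. For $s\le L$, the sum of $\alpha$ over the $s!$ arrangements of $s$ distinct indices is the coefficient of a squarefree monomial in $c(\sum_jx_j)^s$, which is $c\,s!$. Second, with $\Sym(s)$ acting on positions,
\begin{equation}
\label{eq:orbit}
\frac1{s!}\sum_{\tau\in\Sym(s)}|\phi(\tau\rho)|\le\tn T\qquad\text{for every }\rho.
\end{equation}
If $\rho$ has at most $L$ blocks, this follows from the triangle inequality. Otherwise it follows from $|c|=|\alpha(1,\dots,1)|\le\tn T$.

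Let $\mathfrak m$ be the M\"obius function of the partition lattice, and put $\psi(\pi):=\sum_{\rho\le\pi}\mathfrak m(\rho,\pi)\phi(\rho)$. Then $\phi(\ker j)=\sum_{\pi\le\ker j}\psi(\pi)$, so
\begin{equation}
\E_\sigma T^\sigma=\sum_\pi\psi(\pi)H_\pi=cH^s+\sum_{\pi\ne\hat0}\psi(\pi)H_\pi.
\end{equation}
Lemma~\ref{lem:contract} now gives
\begin{equation}
\label{eq:double}
\norm{\E_\sigma T^\sigma-cH^s}
\le\sum_{\pi\ne\hat0}\sum_{\rho\le\pi}|\mathfrak m(\rho,\pi)|\,w(\pi)\,|\phi(\rho)|
\le\tn T\sum_{\pi\ne\hat0}w(\pi)\sum_{\rho\le\pi}|\mathfrak m(\rho,\pi)|.
\end{equation}
For the second inequality, note that the range of summation and the factor $|\mathfrak m(\rho,\pi)|w(\pi)$ are invariant under $(\rho,\pi)\mapsto(\tau\rho,\tau\pi)$. We may therefore average over $\tau$ and apply \eqref{eq:orbit}.

It remains to count. We have $|\mathfrak m(\rho,\pi)|=\prod_{B\in\pi}(n_B-1)!$, where $n_B$ is the number of blocks of $\rho$ inside $B$ \cite{Sta}. Hence $\sum_{\rho\le\pi}|\mathfrak m(\rho,\pi)|=\prod_{B\in\pi}a_{|B|}$, where
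\begin{equation}
\sum_{m\ge1}a_m\frac{y^m}{m!}=\sum_{n\ge1}(n-1)!\,\frac{(e^y-1)^n}{n!}=-\log(2-e^y).
\end{equation}
In particular $a_1=1$. By the exponential formula \cite{Sta}, $\sum_\pi\prod_{B\in\pi}a_{|B|}w_{|B|}$ is $s!$ times the coefficient of $x^s$ in
\begin{equation}
\exp\bigl(hx-vx-\log(2-e^{vx})\bigr)=\frac{e^{hx}}{1-(e^{vx}-1)^2}.
\end{equation}
Omitting $\pi=\hat0$ subtracts $e^{hx}$ and leaves $D(x)$. This proves \eqref{eq:resum}.

Finally, let $y:=v/\mu\le1/2<\log2$. The series converges at $x=1/\mu$, and $e^y-1\le ye^y$ gives
\begin{equation}
D(1/\mu)\le\frac{e^{h/\mu+2y}\,y^2}{1-(e^{1/2}-1)^2}=\frac{e\,y^2}{1-(e^{1/2}-1)^2}\le5y^2.\qedhere
\end{equation}
\end{proof}

\section{Error bounds}
\label{sec:bounds}

By a \emph{product formula} we mean a finite product
\begin{equation}
S(\lambda)=\prod_a\exp(q_a\lambda X_{j_a})=\sum_{s\ge0}\lambda^sT_s
\end{equation}
with real $q_a$ such that $\sum_{a:j_a=j}q_a=1$ for every $j$. It has \emph{weight} at most $W$ if $\sum_{a:j_a=j}|q_a|\le W$ for every $j$. When the variables commute, $T_s$ reduces to $(\sum_jx_j)^s/s!$. If we also take absolute values of coefficients, $S(\lambda)$ is dominated by $\exp(W\lambda\sum_jx_j)$, so
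\begin{equation}
\label{eq:weight}
\tn{T_s}\le W^s/s!.
\end{equation}

It is convenient to let the order conditions hold only approximately. We call $S$ a \emph{$(p,W,\eta)$-formula} if it has weight at most $W$ and
\begin{equation}
\label{eq:defect}
\tn{T_s-X^s/s!}\le\eta\,W^s/s!\qquad\text{for all }s\le p.
\end{equation}
Since $|p_k|\le1$ and $|1-4p_k|\le1$, Suzuki's $S_{2k}$ is a $(2k,5^{k-1},0)$-formula.

\begin{theorem}[Spectral-norm scaling of the randomized error]
\label{thm:main}
Let $H_1,\dots,H_L$ be Hermitian matrices, let $h,v,\mu$ be as in \eqref{eq:params}, and let $S$ be a $(p,W,\eta)$-formula. For $t>0$ and any integer $r\ge W\mu t$,
\begin{equation}
\label{eq:main}
\norm{\mathcal V(-it)-\bigl(\E_\sigma\,\mathcal S^\sigma(-it/r)\bigr)^r}_\diamond
\le20\,r\,\frac{v^2}{\mu^2}\,\max\biggl\{\eta,\Bigl(\frac{W\mu t}r\Bigr)^{p+1}\biggr\}.
\end{equation}
In particular, if $\eta=0$, the error is at most $20\,v^2\mu^{p-1}(Wt)^{p+1}/r^p$.
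\end{theorem}
\begin{proof}
For $1\le s\le p$, apply Lemma~\ref{lem:resum} to $T_s-X^s/s!$ with $c=0$. For $s>p$, apply it to $T_s$ with $c=1/s!$. By \eqref{eq:defect} and \eqref{eq:weight},
\begin{equation}
\norm{\E_\sigma T_s^\sigma-\frac{H^s}{s!}}\le
\begin{cases}\eta\,W^sD_s&s\le p,\\ W^sD_s&s>p.\end{cases}
\end{equation}
Put $z:=W\mu t/r\le1$. Summing the Taylor series gives
\begin{equation}
\norm{\E_\sigma S^\sigma(-it/r)-V(-it/r)}
\le\eta\sum_{s\le p}z^s\frac{D_s}{\mu^s}+\sum_{s>p}z^s\frac{D_s}{\mu^s}
\le\frac{5v^2}{\mu^2}\max\{\eta,z^{p+1}\}.
\end{equation}
Lemma~\ref{lem:mix} turns this into a diamond-norm bound for one segment, and the errors of the $r$ segments add.
\end{proof}

This proves \eqref{eq:new}. The proof uses the order conditions only after averaging. For example, the permuted first-order formula $\prod_je^{\lambda H_{\sigma(j)}}$ satisfies $\E_\sigma T_2^\sigma=H^2/2$, so its error is at most $20v^2\mu t^3/r^2$ for $r\ge\mu t$.

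\section{Formulas of polynomial length}
\label{sec:poly}

The length of $S_{2k}$ is exponential in $k$. To obtain a polylogarithmic overhead from Theorem~\ref{thm:main}, we use the following formula instead.

\begin{lemma}
\label{lem:poly}
For every $p\ge2$ there is an explicit $(p,\,2p,\,3\cdot4^{-p})$-formula that is a product of $O(p^3\log p)$ stages $S_2(q\lambda)$. The real step sizes $q$ depend only on $p$.
\end{lemma}

The construction is that of Murota, Dai, and Koczor \cite{MDK26}, who apply the identity below to a family of approximations with a continuously variable step size. We use geometrically decreasing steps in place of their family. This makes the formula longer than theirs, but it gives a short proof of \eqref{eq:defect} that is uniform in $L$.

\begin{lemma}[Polygon cancellation \cite{MDK26}]
\label{lem:polygon}
Let $F(z)=1+\sum_{m\ge1}F_mz^m$ be a formal power series with noncommuting coefficients, and let $p\ge2$. Then
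\begin{equation}
\prod_{j=1}^{2p-1}F\Bigl(z\sin^2\frac{\pi j}{2p}\Bigr)^{(-1)^{j+1}}=1+O(z^p).
\end{equation}
\end{lemma}

We recall their argument. Consider $\prod_{j=0}^{2p-1}F(z\sin^2(\frac\theta2+\frac{\pi j}{2p}))^{(-1)^{j+1}}$. When $\theta$ is an odd multiple of $\pi/2p$, the factors cancel in pairs after a cyclic shift. For $1\le m<p$, the coefficient of $z^m$ is then a trigonometric polynomial in $\theta$ of degree at most $m$ with $2p$ zeros. It therefore vanishes identically, and in particular at $\theta=0$.

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
We work modulo $\lambda^{p+1}$. For a series $A=\sum_s\lambda^sA_s$ with $A_s$ homogeneous of degree $s$, write $A\prec Ce^{bx}$ if $\tn{A_s}\le Cb^s/s!$ for all $s\le p$. By \eqref{eq:normfacts}, such bounds can be multiplied. Write $S_2(\lambda)=\sum_a\lambda^aZ_a$, so that $Z_1=X$ and $\tn{Z_a}\le1/a!$.

For complex $\delta$ with $0<|\delta|\le1/(2p)$, let $\rho:=e^{-\delta}$. Define $Q_\delta(\lambda)=\sum_s\lambda^sQ_{\delta,s}$ by $Q_{\delta,0}=1$ and
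\begin{equation}
\label{eq:Q}
Q_\delta(\lambda)=S_2((1-\rho)\lambda)\,Q_\delta(\rho\lambda),
\quad\text{that is,}\quad
Q_{\delta,s}=\sum_{a=1}^s\frac{(1-\rho)^a\rho^{s-a}}{1-\rho^s}\,Z_aQ_{\delta,s-a}.
\end{equation}
The coefficients extend analytically to $\delta=0$, where the recursion gives $Q_0(\lambda)=e^{\lambda X}$. They are also even in $\delta$. Indeed, replacing $\lambda$ by $\lambda/\rho$ and using $S_2(-\lambda)=S_2(\lambda)^{-1}$ turns \eqref{eq:Q} into the same equation with $1/\rho$ in place of $\rho$.

We claim that $Q_\delta\prec e^{4x}$. For $|z|\le1/2$ we have $0.7|z|\le|1-e^{-z}|\le1.3|z|$. Hence $|1-\rho|\le1/p$ and $|(1-\rho)\rho^{s-a}/(1-\rho^s)|\le3.1/s$. Induction on $s$, together with $(s-1)!/(s-a)!\le p^{a-1}$, gives
\begin{equation}
\tn{Q_{\delta,s}}\le\frac{3.1}s\sum_{a=1}^s\frac{p^{1-a}}{a!}\,\frac{4^{s-a}}{(s-a)!}
\le3.1\,(e^{1/4}-1)\,\frac{4^s}{s!}\le\frac{4^s}{s!}.
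\end{equation}
The inverse satisfies $Q_\delta(\lambda)^{-1}=Q_\delta(\rho\lambda)^{-1}S_2(-(1-\rho)\lambda)$, so it obeys the same bound.

Now let $\delta_j:=\delta\sin(\pi j/2p)$ and
\begin{equation}
R_\delta:=Q_{\delta_1}Q_{\delta_2}^{-1}Q_{\delta_3}\cdots Q_{\delta_{2p-1}}\prec e^{8px}.
\end{equation}
Lemma~\ref{lem:polygon}, with $F(\delta^2):=Q_\delta\,e^{-\lambda X}$, shows that $R_\delta-e^{\lambda X}$ vanishes to order $2p$ at $\delta=0$. Fix $\delta:=1/(8p)$. The Schwarz lemma on the disk of radius $1/(2p)$ gives
\begin{equation}
R_\delta-e^{\lambda X}\prec2\cdot16^{-p}e^{8px}.
\end{equation}

It remains to replace each $Q_{\delta_j}$ by a finite product. With $\rho=e^{-\delta_j}$, let $J$ be the least integer such that $\zeta:=\rho^J\le16^{-p}/(16p)$. Iterating \eqref{eq:Q} gives $Q_{\delta_j}(\lambda)=\Pi(\lambda)Q_{\delta_j}(\zeta\lambda)$, where $\Pi(\lambda):=\prod_{a=0}^{J-1}S_2((1-\rho)\rho^a\lambda)$. Define $\widetilde Q_j(\lambda):=\Pi(\lambda)S_2(\zeta\lambda)$, whose steps are positive and sum to $1$. The series $Q_{\delta_j}(\zeta\lambda)^{\pm1}-S_2(\zeta\lambda)^{\pm1}$ has no constant term, and its $s$th coefficient has norm at most $2(4\zeta)^s/s!\le8\zeta/s!$. Since $\Pi^{\pm1}\prec e^x$, we get $Q_{\delta_j}^{\pm1}-\widetilde Q_j^{\pm1}\prec8\zeta e^{4x}$.

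The product formula $S:=\widetilde Q_1\widetilde Q_2^{-1}\cdots\widetilde Q_{2p-1}$ has weight at most $2p$. Replacing the factors one at a time shows that $S-R_\delta\prec16^{-p}e^{8px}$. Thus for $s\le p$,
\begin{equation}
\tn{T_s-X^s/s!}\le3\cdot16^{-p}\,\frac{(8p)^s}{s!}\le3\cdot4^{-p}\,\frac{(2p)^s}{s!}.
\end{equation}
The number of stages is $\sum_jO(p/\delta_j)=O(p^3\log p)$.
\end{proof}

\section{Algorithm performance and comparisons}
\label{sec:performance}

We now count exponentials. The precision enters only through the ratio
\begin{equation}
\chi:=\frac{v^2t}{\mu\epsilon}.
\end{equation}

\begin{theorem}[Simulation cost]
\label{thm:cost}
Suppose that \eqref{eq:params} holds and $\mu t\ge1$, and let $\ell:=\log(3+\chi)$. For fixed $k$, the randomly permuted formula $S_{2k}$ achieves diamond-norm error $\epsilon$ with
\begin{equation}
\label{eq:costsuzuki}
O\bigl(L\mu t\,(1+\chi)^{1/2k}\bigr)
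\end{equation}
exponentials. The randomly permuted formula of Lemma~\ref{lem:poly} does so with
\begin{equation}
\label{eq:costpoly}
O\bigl(L\mu t\,\ell^4\log\ell\bigr)
\end{equation}
exponentials. Neither uses ancillas, and the constants are independent of the dimension.
\end{theorem}
\begin{proof}
For the first claim, apply Theorem~\ref{thm:main} with $W=5^{k-1}$ and $r=\lceil W\mu t(1+20W\chi)^{1/2k}\rceil$. For the second, take $r=\lceil8p\mu t\rceil\le9p\mu t$. The right-hand side of \eqref{eq:main} is then at most $540\,p\,4^{-p}\chi\epsilon$, which is at most $\epsilon$ for $p=\lceil\log_2(540(1+\chi))\rceil$. Each segment has $O(Lp^3\log p)$ exponentials.
\end{proof}

\begin{corollary}[Pauli Hamiltonians]
\label{cor:pauli}
Let $H=\sum_{j=1}^Lc_jP_j$, with real $c_j$ and distinct $n$-qubit Pauli strings $P_j$. Suppose that $\norm H\le h$ and $ht\ge1$, and let $\ell:=\log(3+ht/\epsilon)$. Then $e^{-iHt}$ can be implemented to diamond-norm error $\epsilon$ by a random product of $O(Lht\,\ell^4\log\ell)$ rotations $e^{-i\theta P_j}$.
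\end{corollary}
\begin{proof}
We have $\lVert\sum_j(c_jP_j)^2\rVert=\sum_jc_j^2=2^{-n}\tr H^2\le h^2$. Apply Theorem~\ref{thm:cost} with $v=h$.
\end{proof}

Adding a control qubit to every summand changes neither $h$ nor $v$, so the same bounds hold for controlled evolution.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llc}
\hline
Method & Number of Pauli operations & Ancillas\\
\hline
Suzuki \cite{BACS07,CSTWZ21} & $L\Gamma t\,(\Gamma t/\epsilon)^{1/2k}$ & no\\
Permuted Suzuki \cite{COS19} & $L^2\Lambda t\,\bigl[(L\Lambda t/\epsilon)^{1/(4k+1)}+(\Lambda t/\epsilon)^{1/2k}\bigr]$ & no\\
Random corrections \cite{CBH24} & $L^2\Lambda t\,(L\Lambda t/\epsilon)^{1/(4k+1)}$ & no\\
qDRIFT \cite{Cam19} & $\Gamma^2t^2/\epsilon$ & no\\
Polygon formula \cite{MDK26} & $L\Gamma t\,\polylog(\Gamma t/\epsilon)$ & no\\
Qubitization \cite{LC19} & $L\,(\Gamma t+\log(1/\epsilon))$ & yes\\
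\hline
Permuted Suzuki, by \eqref{eq:costsuzuki} & $L\norm Ht\,(\norm Ht/\epsilon)^{1/2k}$ & no\\
Corollary~\ref{cor:pauli} & $L\norm Ht\,\polylog(\norm Ht/\epsilon)$ & no\\
\hline
\end{tabular}
\caption{Asymptotic upper bounds for a general sum of $L$ Pauli strings, where $\Gamma/\sqrt L\le\norm H\le\Gamma\le L\Lambda$. The bound of \cite{MDK26} is stated there for fixed $L$; we have included the length of a stage.}
\label{tab:compare}
\end{table}

Table~\ref{tab:compare} collects the bounds. For a concrete case, take $L$ distinct Pauli strings on $n$ qubits with coefficients $\pm1$, and let $t\ge1$. For most choices of signs, $\norm H=O(\sqrt{nL})$ \cite{Tro12}. Every earlier entry of the table is then at least of order $L^2t$, whereas Corollary~\ref{cor:pauli} gives $L^{3/2}\sqrt n\,t$ up to logarithms. The random signs only supply an example: the corollary applies to any Hamiltonian of that norm.

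Low's algorithm for $s$-sparse matrices \cite{Low19} also depends on the spectral norm, using about $\sqrt s\norm Ht$ queries. A general Pauli sum has sparsity up to $L$, however, and computing an entry from the list of terms takes order $L$ operations. This route gives $L^{3/2}\norm Ht$, which is at least $L\Gamma t$.

Theorem~\ref{thm:cost} improves on \cite{COS19} even if we know only that $\norm{H_j}\le1$. Taking $h=L$ and $v=\sqrt L$ gives $\chi\le t/\epsilon$, and hence the costs
\begin{equation}
O\bigl(tL^2(1+t/\epsilon)^{1/2k}\bigr)\qquad\text{and}\qquad tL^2\polylog(3+t/\epsilon).
\end{equation}
Both are exactly quadratic in $L$. At second order, a bound of this form also appears in work on open systems \cite{DSP24}.

\section{Local Hamiltonians}
\label{sec:local}

An operator on $n$ qubits is \emph{$d$-local} if its Pauli expansion contains only strings of weight at most $d$. Let $A^{(i)}$ be the part of the Pauli expansion of $A$ that acts nontrivially on qubit $i$. For a $d$-local Hamiltonian $H=\sum_jc_jP_j$, commutator bounds give the leading cost $Lg_1t$ \cite{CSTWZ21}, where $g_1$ is the largest sum of the $|c_j|$ over the strings acting on one qubit. Random ordering lets us replace $g_1$ by $\max_i\lVert H^{(i)}\rVert\le g_1$. Up to a factor of two, this is the quantum Lipschitz constant of \cite{DMTL21}.

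\begin{theorem}[Local spectral-norm scaling]
\label{thm:local}
Fix $d$. Let $H=\sum_{j=1}^LH_j$, where $H_j=c_jP_j$, the $c_j$ are real, and the $P_j$ are distinct nonidentity Pauli strings of weight at most $d$ on $n\ge2$ qubits. Suppose that $\max_i\lVert H^{(i)}\rVert\le g$, $gt\ge1$, and $0<\epsilon,\delta\le1/2$. Then there are $p$ and $r$ such that the formula $S$ of Lemma~\ref{lem:poly} satisfies
\begin{equation}
\Pr_\sigma\bigl[\,\norm{S^\sigma(-it/r)^r-V(-it)}\le\epsilon\,\bigr]\ge1-\delta,
\end{equation}
and $S^\sigma(-it/r)^r$ contains $Lgt\polylog(ngt/\epsilon\delta)$ exponentials.
\end{theorem}

Here a single permutation is used throughout, and the error is in spectral norm. If all strings of weight $d$ appear with typical signs, then $g_1=\Theta(n^{d-1})$ while $g=O(n^{d/2})$, a polynomial saving for $d\ge3$. Chen and Brand\~ao \cite{CB24} obtained savings of this kind for Hamiltonians with random coefficients. Theorem~\ref{thm:local} makes no assumption on how the coefficients arise.

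The proof uses two lemmas, both based on viewing a local operator as a polynomial, as in \cite{VZ24}. For $A=\sum_Pa_PP$ with complex coefficients and $x\in\mathbb R^{3n}$, define
\begin{equation}
f_A(x):=\sum_Pa_P\prod_{i:\,P_i\ne I}x_{i,P_i},\qquad
\norm A_\square:=\max_{x\in[-3,3]^{3n}}|f_A(x)|,\qquad
\Lip(A):=\max_i\lVert A^{(i)}\rVert_\square,
\end{equation}
where $P_i$ in the product denotes the factor of the string $P$ on qubit $i$. Part (iii) of the first lemma is known with the local 1-norm in place of $\Lip$ \cite{Kuw16}.

\begin{lemma}
\label{lem:bernstein}
Let $A$ be $d$-local and traceless. Then
\textup{(i)} $\norm A\le\norm A_\square\le11^d\norm A$;
\textup{(ii)} $\norm A\le n\Lip(A)$; and
\textup{(iii)} $\norm{[A,O]}\le4m\Lip(A)\norm O$ for every $m$-local $O$.
\end{lemma}
\begin{proof}
Choose a uniformly random Pauli axis $b_i$ for each qubit. Let $A_b:=\sum_P3^{|P|}a_PP$, where $|P|$ is the weight and the sum is over strings that agree with $b$ on their support. Then $A=\E_bA_b$. The operator $A_b$ is diagonal in the product basis $b$, and its eigenvalues are the values of $f_A$ at points with $x_{i,b_i}=\pm3$ and all other coordinates zero. This gives $\norm A\le\norm A_\square$.

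Conversely, fix $x\in[-3,3]^{3n}$. For real $y$ with $|y|\le1/(3\sqrt3)$, the number $f_A(yx)$ is the expectation of $A$ in a product state. It is a polynomial in $y$ of degree at most $d$, so Chebyshev's growth bound gives $|f_A(x)|\le(6\sqrt3)^d\norm A$. This proves (i).

For (ii), set the variables to zero one qubit at a time. Each step changes $f_A$ by a value of some $f_{A^{(i)}}$, and $f_A(0)=0$.

For (iii), first let $A$ be Hermitian. Flipping one qubit changes the eigenvalue of $A_b$ by at most $2\Lip(A)$, and $O$ only connects basis states that differ on at most $m$ qubits. Thus every matrix element of $e^{isA_b}Oe^{-isA_b}$ between unit vectors is an exponential sum in $s$ with frequencies of size at most $2m\Lip(A)$. It is bounded by $\norm O$ on the real line. Bernstein's inequality bounds its derivative at $s=0$, giving $\norm{[A_b,O]}\le2m\Lip(A)\norm O$. Now average over $b$. For general $A$, treat the real and imaginary parts of the coefficients separately.
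\end{proof}

The second lemma says that random phases do not greatly increase the norm of a local operator. For polynomials on the Boolean cube, this phenomenon was established by Astashkin and Lykov \cite{AL24}. We prove the version we need.

\begin{lemma}
\label{lem:phases}
Let $B=\sum_jb_jP_j$ be the Pauli expansion of a $d$-local traceless Hermitian operator. Let $\xi_j$ be independent complex random variables with mean zero and $|\xi_j|\le1$. With probability at least $1-\delta$,
\begin{equation}
\Bigl\lVert\sum_j\xi_jb_jP_j\Bigr\rVert_\square\le\Bigl(8d^2e^d+\sqrt{2\log(1/\delta)}\Bigr)\norm B_\square.
\end{equation}
\end{lemma}
\begin{proof}
Write $F(z):=f_B(3z)=\sum_ja_jz_{S_j}$, where the $z_{S_j}=\prod_{u\in S_j}z_u$ are distinct nonconstant monomials. By multilinearity, the quantity to be bounded is $Z:=\max_z|\sum_j\xi_ja_jz_{S_j}|$, with $z$ ranging over $\{\pm1\}^{3n}$. Let $I_u:=(\sum_{j:u\in S_j}a_j^2)^{1/2}$, the $L^2$ norm of $\partial_uF$ on this cube.

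We first bound $\sum_uI_u$, following \cite{FHKL16}. Fix a vertex $z$, and multiply by $y\in[-1,1]$ all coordinates with $z_u\partial_uF(z)>0$. This gives a polynomial in $y$ of degree at most $d$ that is bounded by $\norm B_\square$. By Markov's inequality for polynomials, its derivative at $y=1$ is at most $d^2\norm B_\square$. Doing the same for the other coordinates gives $\sum_u|\partial_uF(z)|\le2d^2\norm B_\square$. For degree at most $d$, the $L^2$ norm on the cube is at most $e^d$ times the $L^1$ norm \cite[Theorem~9.22]{ODo14}. Hence $\sum_uI_u\le2d^2e^d\norm B_\square$.

Next, $Z$ is at most the sum over $\omega\in\{\pm1,\pm i\}$ of the nonnegative quantities $\max_z\sum_j\mathrm{Re}(\omega\xi_j)a_jz_{S_j}$. Each is a convex function of independent mean-zero variables in $[-1,1]$. By Jensen's inequality, its mean does not decrease if we replace these variables by random signs, and then by $\sqrt{\pi/2}\,G_j$ with independent standard Gaussians $G_j$. For any two vertices,
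\begin{equation}
\sum_ja_j^2(z_{S_j}-z'_{S_j})^2\le\sum_uI_u^2(z_u-z'_u)^2.
\end{equation}
The Sudakov--Fernique comparison \cite{Ver18} therefore gives
\begin{equation}
\E\max_z\sum_jG_ja_jz_{S_j}\le\E\max_z\sum_uG'_uI_uz_u=\sqrt{2/\pi}\,\sum_uI_u,
\end{equation}
where the $G'_u$ are also independent standard Gaussians. Thus $\E Z\le4\sum_uI_u$. Finally, changing $\xi_j$ changes $Z$ by at most $2|a_j|$, and $\sum_ja_j^2\le\norm B_\square^2$. The bounded differences inequality \cite{Ver18} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Constants in this proof may depend on $d$. Let $\ell:=\log(ngt/\epsilon\delta)$. Since $L\le(4n)^d$, we have $\log L=O(\ell)$.

We first identify a good event. Give the summands independent uniform labels $u_j\in\{0,\dots,K-1\}$, where $K:=\lceil L^2/\delta\rceil$. Sorting by label, with ties broken at random, produces a uniform permutation $\sigma$. The labels are distinct except with probability $\delta/2$. For the $2K$ frequencies $\omega\in\frac\pi K\mathbb Z_{2K}$, define
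\begin{equation}
H(\omega):=\sum_je^{i\omega u_j}H_j=m_\omega H+\sum_j(e^{i\omega u_j}-m_\omega)H_j,\qquad m_\omega:=\E e^{i\omega u_1}.
\end{equation}
Apply Lemma~\ref{lem:phases} to each $H^{(i)}$ with $\xi_j=(e^{i\omega u_j}-m_\omega)/2$ and failure probability $\delta/(4Kn)$, and use Lemma~\ref{lem:bernstein}(i). With probability at least $1-\delta$, the labels are distinct and
\begin{equation}
\Lip(H(\omega))\le\tilde g\quad\text{for all }\omega,
\end{equation}
for a fixed number $\tilde g$ with $g\le\tilde g=O(g\sqrt\ell)$. Assume this from now on. Note that $\norm{H_j}\le\tilde g$ for all $j$.

The formula $S^\sigma$ consists of $\kappa=O(p^3\log p)$ sweeps through the summands, each in increasing or decreasing order of label. The coefficients of the sweeps have absolute sum at most $W=2p$. Write $S^\sigma(\lambda)=\prod_{z=1}^{\kappa L}e^{\lambda A_z}$. Let $U_y$ be the product of the factors with $z\ge y$, and let $G_y:=U_y'U_y^{-1}$. Then
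\begin{equation}
\label{eq:Grec}
G_y(\lambda)=A_y+e^{\lambda\ad A_y}G_{y+1}(\lambda),\qquad G_{\kappa L+1}=0,
\end{equation}
and the coefficient of $\lambda^m$ in $G_y$ is
\begin{equation}
G_{y,m}=\sum_{y\le z_1\le\dots\le z_m<z_{m+1}}\frac{\ad A_{z_1}\cdots\ad A_{z_m}(A_{z_{m+1}})}{\prod_z\#\{a\le m:z_a=z\}!}.
\end{equation}

To bound this sum, fix the sweep containing each $z_a$, and fix which of the relations $z_a\le z_{a+1}$ are equalities. The denominator is then constant. If $z_a$ carries the summand $H_{j_a}$, the constraint on $(j_1,\dots,j_{m+1})$ is a product of $m+1$ indicator functions: one of $u_{j_1}$, and one of each difference $u_{j_{a+1}}-u_{j_a}$. Each is the indicator of an arc of $\mathbb Z_{2K}$, possibly empty or full. The Fourier coefficient of an arc at an index $b$ with $0<|b|\le K$ has size at most $1/(2|b|)$, so its coefficients have absolute sum at most $\beta:=2+\log K$. After expanding the indicators, the sums over the $j_a$ decouple. We obtain a linear combination, with coefficients of absolute sum at most $\beta^{m+1}$, of operators
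\begin{equation}
\ad H(\omega_1)\cdots\ad H(\omega_m)\bigl(H(\omega_{m+1})\bigr).
\end{equation}
A nested commutator with $a$ such entries is $ad$-local. By Lemma~\ref{lem:bernstein}, each displayed operator thus has norm at most $n\tilde g\,m!\,(4d\tilde g)^m$. Summing over the sweeps and the at most $2^m$ equality patterns gives
\begin{equation}
\norm{G_{y,m}}\le n\,m!\,\gamma^{m+1},\qquad\gamma:=8d\beta W\tilde g.
\end{equation}

Now let $1\le M\le p$, let $M\gamma\tau\le1/2$, and let $\lambda$ be imaginary with $|\lambda|\le\tau$. By \eqref{eq:Grec}, the remainder $R_y:=G_y-\sum_{m<M}\lambda^mG_{y,m}$ satisfies
\begin{equation}
R_y=e^{\lambda\ad A_y}R_{y+1}+\sum_{m<M}\lambda^m\Bigl(e^{\lambda\ad A_y}-\sum_{a<M-m}\frac{(\lambda\ad A_y)^a}{a!}\Bigr)G_{y+1,m}.
\end{equation}
The map $e^{\lambda\ad A_y}$ is an isometry and $2\norm{A_y}\le\gamma$, so the map in parentheses has norm at most $(\gamma\tau)^{M-m}$. Using $\sum_{m<M}m!\le M!$, we find
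\begin{equation}
\label{eq:rem}
\tau\norm{R_1}\le\kappa Ln\,M!\,(\gamma\tau)^{M+1}\le\kappa Ln\,2^{-M}.
\end{equation}

The lower-order terms are controlled by the order conditions. As formal series, $S'S^{-1}-X=(E'-XE)S^{-1}$ with $E:=S-e^{\lambda X}$. For $m<p$, equations \eqref{eq:weight} and \eqref{eq:defect} bound the coefficient of $\lambda^m$ by $\eta(2W)^{m+1}/m!$ in the norm $\tn\cdot$, where $\eta=3\cdot4^{-p}$. Since $2W\Gamma\tau\le L\gamma\tau\le L$, equation \eqref{eq:normfacts} gives
\begin{equation}
\label{eq:low}
\tau\,\Bigl\lVert\sum_{m<M}\lambda^mG_{1,m}-H\Bigr\rVert\le e\,\eta L^M.
\end{equation}

Integrating $(V^{-1}S^\sigma)'=V^{-1}(G_1-H)S^\sigma$ shows that $\norm{S^\sigma(-i\tau)-V(-i\tau)}$ is at most the sum of the bounds \eqref{eq:rem} and \eqref{eq:low}. Take $p:=M\lceil\log_2(2L)\rceil$ and $r:=\lceil2M\gamma t\rceil$. The total error is at most
\begin{equation}
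r\,(\kappa Ln+3e)\,2^{-M}\le e^{O(\ell)}M^{O(1)}2^{-M},
\end{equation}
which is at most $\epsilon$ for some $M=O(\ell)$. The number of exponentials is $\kappa Lr=Lgt\,\ell^{O(1)}$.
\end{proof}

\section{Lower bound}
\label{sec:lower}

We now show that the factor $L\mu t$ in Theorem~\ref{thm:cost} is necessary throughout the range $h/\sqrt L\le v\le h$. The lower bound of \cite{ZAH26} applies to general circuits, but uses time-dependent Hamiltonians with $\norm H=\Gamma$. Ours applies only to products of exponentials of the summands. It uses one time-independent Hamiltonian, which the algorithm may know completely.

\begin{theorem}[Lower bound for product formulas]
\label{thm:lower}
Let $L$ be even, $ht\ge1$, $h/\sqrt L\le v\le h$, and $\epsilon\le\frac1{52}\min\{1,v^2t/h\}$. There are Hermitian $H_1,\dots,H_L$ satisfying \eqref{eq:params} with the following property. If a mixture of products of at most $N$ exponentials $e^{-isH_j}$, with arbitrary real times $s$, is within diamond distance $\epsilon$ of $\mathcal V(-it)$, then $N\ge Lht/105$.
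\end{theorem}

The hard instance couples one state to many ladders of energy levels. The true evolution mainly excites the levels near resonance, and a few pulses per ladder cannot be so selective. We quantify this with a discrete version of an argument of Borwein and Erd\'elyi \cite{BE00}.

\begin{lemma}
\label{lem:nik}
If $f(l)=\sum_{a=1}^m\beta_ae^{-i\omega_al}$ and $K\ge0$ is an integer, then $|f(0)|^2\le\frac m{K+1}\sum_{l=-K}^K|f(l)|^2$.
\end{lemma}
\begin{proof}
Restrict the $m$ exponentials to $\{0,\dots,K\}$, and let $\Pi$ be the orthogonal projector onto their span. Since $\tr\Pi\le m$, some diagonal entry $\Pi_{l_0l_0}$ is at most $m/(K+1)$. The translate $l\mapsto f(l-l_0)$ lies in this span. By Cauchy--Schwarz, $|f(0)|^2\le\Pi_{l_0l_0}\sum_{l=0}^K|f(l-l_0)|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Rescale so that $t=1$. Let $M:=L/2$, $K:=\lfloor h/2\rfloor$, and $\theta^2:=\frac1{13}\min\{1,v^2/h\}$. Take an orthonormal basis consisting of $\ket\star$ and the states $\ket{j,l}$ with $j\in[M]$ and $-K\le l\le K$. For $j\in[M]$, set
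\begin{equation}
H_j:=\frac\theta{\sqrt M}\sum_l\bigl(\ket{j,l}\bra\star+\ket\star\bra{j,l}\bigr),\qquad
H_{M+j}:=\frac1M\sum_{j',l}l\,\ket{j',l}\bra{j',l}.
\end{equation}
Since $2K+1\le2h$, we have $\theta^2(2K+1)\le v^2/4$. Therefore
\begin{equation}
\norm H\le K+\theta\sqrt{2K+1}\le h,\qquad
\Bigl\lVert\sum_{j=1}^LH_j^2\Bigr\rVert\le\theta^2(2K+1)+\frac{K^2}M\le v^2.
\end{equation}

Let $\ket l:=M^{-1/2}\sum_j\ket{j,l}$. The ideal evolution of $\ket\star$ has the form $a(s)\ket\star+\sum_lb_l(s)\ket l$, where
\begin{equation}
b_l(s)=-i\theta\int_0^se^{-il(s-s')}a(s')\,ds',\qquad
\dot a(s)=-\theta^2\int_0^s\sum_le^{-il(s-s')}a(s')\,ds'.
\end{equation}
The kernel in the second equation is real and $a(0)=1$, so $a$ is real. Bessel's inequality on $[0,2\pi]$ gives $\sum_l|b_l(s)|^2\le2\pi\theta^2\le1/2$ for $s\le1$. By continuity $a(s)\ge1/\sqrt2$ on $[0,1]$, so $|b_0(1)|^2\ge\theta^2/2$. Thus the ideal evolution leaves $\ket\star$ with probability at most $2\pi\theta^2$, and reaches $\ket0$ with probability at least $\theta^2/2$.

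Now let $U$ be a product of at most $N$ exponentials, of which $N_j$ involve $H_j$, and put $f_j(l):=\bra{j,l}U\ket\star$ for $j\in[M]$. An exponential of $H_j$ adds a constant to $f_j$ and leaves the other $f_{j'}$ unchanged. An exponential of $H_{M+j}$ multiplies all of these functions by $e^{-i\omega l}$ for some real $\omega$. Hence $f_j$ is a sum of at most $N_j$ exponentials. By Lemma~\ref{lem:nik} and Cauchy--Schwarz,
\begin{equation}
|\bra0U\ket\star|^2\le\frac1M\Bigl(\sum_j|f_j(0)|\Bigr)^2\le\frac N{M(K+1)}\sum_{j,l}|f_j(l)|^2.
\end{equation}
The last sum is the probability of leaving $\ket\star$. Averaging over the mixture and comparing with the ideal probabilities gives
\begin{equation}
\frac{\theta^2}2-\epsilon\le\frac N{M(K+1)}\,(2\pi\theta^2+\epsilon).
\end{equation}
Since $\epsilon\le\theta^2/4$ and $M(K+1)\ge Lh/4$, we conclude that $N\ge Lh/(32\pi+4)\ge Lh/105$.
\end{proof}

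\section{Discussion}
\label{sec:discussion}

The previously proven benefit of randomly ordering the summands was a small power of $L$ that shrinks as the order grows. Our results show a benefit that persists at every order: the 1-norm is replaced by $\norm H+\lVert\sum_jH_j^2\rVert^{1/2}$. For Pauli Hamiltonians this is the spectral norm up to a constant, and for local ones a local spectral norm suffices.

The results have some limitations. Choosing $r$ requires an upper bound on $\norm H$ or on its local version, and the saving is only as good as that bound. When $\norm H$ is comparable to $\Gamma$, as for the Heisenberg chain studied in \cite{COS19}, there is no cancellation to exploit. In that case the power of the logarithm in \eqref{eq:costpoly} is worse than that of \cite{MDK26}. We have not optimized the logarithmic factors, and we have made no numerical study of the constants.

Several questions remain. Can the polylogarithmic gap between Theorems~\ref{thm:cost} and~\ref{thm:lower} be closed, and does the lower bound hold with Pauli summands? Can an ordering as good as the one in Theorem~\ref{thm:local} be found deterministically and efficiently? It would also be useful to combine our bound with the sampling of small summands \cite{HW23}, and to extend Theorem~\ref{thm:local} to fermions, where the reduction to product states in Lemma~\ref{lem:bernstein} is not available.

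\end{document}
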